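\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\p{\partial}
\def\sH{\mathsf H}
\def\sE{\mathsf E}
\def\cD{\mathcal D}
\def\cX{\mathcal X}
\def\bM{\mathbf M}
\def\one{\mathbf 1}
\def\vv{\langle v\rangle}

\begin{document}
\title[Failure of the incompressible Euler limit]{Wall friction and failure of the incompressible Euler limit for the Boltzmann equation with Maxwell reflection boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the incompressible Euler limit of the hard-sphere Boltzmann equation can fail in a fixed domain, for well-prepared data and without forcing. Global DiPerna--Lions solutions which start from the steady potential flow past a flat plate do not converge to that flow, even weakly. In the limit the plate exerts a drag whose impulse is of exact order $t^{2/3}$. With Mach number $\eps$ and Knudsen number $\eps^q$, this holds for every accommodation coefficient $\alpha\in[0,1]$ if $1<q\le 11/10$, and for every $q>1$ if $\alpha=O(\eps)$. The proof rests on a wall law, valid for arbitrary finite-energy data, which bounds the friction by the loss of kinetic energy. The same law gives an unconditional error bound for the Euler limit of non-analytic flows between diffusely reflecting walls. The main tool is a polynomial gain of integrability for the fluctuations of large weak solutions.
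\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boltzmann equation with Maxwell boundary condition}
Let $\T=\R/\mathbb Z$. The gas fills $\Omega=\T^3\setminus\Sigma$, where
\[
\Sigma=\{x_3=0,\ |x_1|\le\tfrac14\}\quad\text{(the plate)}\qquad\text{or}\qquad\Sigma=\{x_3=0\}\quad\text{(the channel)}.
\]
Its distribution function $F_\eps(t,x,v)\ge0$ satisfies
\begin{equation}\label{BE}
\eps\p_tF_\eps+v\cdot\nabla_xF_\eps=\frac1{\eps\kappa}Q(F_\eps)\quad\text{in }\R_+\times\Omega\times\R^3,\qquad F_\eps|_{t=0}=F_\eps^{in}.
\end{equation}
Here $\eps$ is the Mach number, $\eps\kappa$ is the Knudsen number and $1/\kappa$ is the Reynolds number. The incompressible Euler scaling is $\eps\to0$, $\kappa\to0$, for instance $\kappa=\eps^{q-1}$ with $q>1$. The collision operator is that of hard spheres,
\[
Q(F)=\iint|v-v_*|(F'F_*'-FF_*)\,d\sigma\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
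\]
where $d\sigma$ is the uniform probability on $\mathbb S^2$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\bar v=(v_1,v_2)$. On each of the two faces of $\Sigma$, let $n=\pm e_3$ be the normal pointing out of the gas. We impose, for $v\cdot n<0$,
\begin{equation}\label{BC}
F_\eps(v)=(1-\alpha)F_\eps(\bar v,-v_3)+\alpha\sqrt{2\pi}\,\mu(v)\int_{v_*\cdot n>0}F_\eps(v_*)\,v_*\cdot n\,dv_*.
\end{equation}
The accommodation coefficient $\alpha\in[0,1]$ may depend on $\eps$. The question is whether the rescaled momentum $m_\eps=\eps^{-1}\int vF_\eps\,dv$ converges to the expected solution of the incompressible Euler equations.

\subsection{Historical remarks}
Without boundary, the limit was proved by De Masi, Esposito and Lebowitz \cite{DEL} for smooth solutions, and by Saint-Raymond \cite{SR} for the renormalized solutions of DiPerna and Lions \cite{DL}. Bardos, Golse and Paillard \cite{BGP} extended the relative entropy method to smooth domains when $\alpha=o(\eps)$. In that regime the friction at the wall disappears.

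For $\alpha$ of order one, a nonlinear Prandtl layer forms, and the published results require analyticity. Jang and Kim \cite{JK} treated the half-space with $\eps$ exponentially small in terms of $\kappa$. Kim and Nguyen \cite{KN} justified the Prandtl expansion near shear flows for $\eps=\kappa^k$ with $k$ large. Jiang, Wang, Wu and Zhang \cite{JWWZ}, whose paper is our starting point, justified the coupled Prandtl and Knudsen layers near shear flows for $q=2$ and $\alpha\in(0,1]$. These works construct particular solutions for which the limit holds. They leave two questions. What can be said about general solutions when $\alpha$ is of order one? Can the limit be false?

For the Navier--Stokes equations, Kato \cite{Kato} reduced the inviscid limit to the vanishing of dissipation in a layer of width $\kappa$. Vasseur and Yang \cite{VY} obtained an unconditional bound, cubic in the slip velocity, on the distance to the Euler flow. Eyink and Quan \cite{EQ} discuss the connection with d'Alembert's paradox, that is, the absence of drag in potential flow. Ideal flows around obstacles of zero thickness were constructed by Lacave \cite{Lac}. In aerodynamics one expects a sharp edge to shed a vortex of size $t^{2/3}$, following Kaden \cite{Kaden} and Pullin \cite{Pullin}.

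\subsection{Notations}
We usually drop the index $\eps$. We write $G=F/\mu$, $\rho=\int F\,dv$, $\vv=(1+|v|^2)^{1/2}$ and $A(v)=v\otimes v-\frac13|v|^2\mathrm{Id}$. Integrals over $\Sigma$ include both faces. The symbol $\int_+$ denotes integration over $v\cdot n>0$ with respect to $d\gamma=|v_3|\mu\,dv$, and $\bar G=\sqrt{2\pi}\int_+G\,d\gamma$. Set
\begin{gather*}
r=\sqrt F-\sqrt\mu,\qquad a=\int r^2dv,\\
\sH=\int(G\log G-G+1)\mu\,dv,\qquad \sE=\int_+\Big(G\log\frac G{\bar G}-G+\bar G\Big)d\gamma.
\end{gather*}
Since $z\log z-z+1\ge(\sqrt z-1)^2$, we have
\begin{equation}\label{hell}
(\sqrt\rho-1)^2\le a\le\sH,\qquad\int_+(\sqrt G-\sqrt{\bar G})^2d\gamma\le\sE.
\end{equation}

For $4\le N\le\infty$, let $Q_N$ be the collision operator with the truncated kernel
\[
B_N=w\min(|v-v_*|,N),\qquad w=(1+\rho/N)^{-1}.
\]
Thus $Q_\infty=Q$. Put $B_0=\min(|v-v_*|,1)$ and
\[
X=F'F_*',\quad Y=FF_*,\quad d=\sqrt X-\sqrt Y,\quad D=\iiint B_Nd^2,\quad D_0=\iiint B_0d^2,
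\]
where $\iiint$ is taken with respect to $d\sigma\,dv\,dv_*$. Note that $D\ge wD_0$.

A \emph{solution of order $N$} is a nonnegative $F\in C(\R_+;L^1)$ which solves \eqref{BE}--\eqref{BC} with $Q_N$ in place of $Q$, whose gain and loss terms are integrable with weight $\vv$ on bounded time intervals, and which satisfies
\begin{equation}\label{ent}
\begin{gathered}
\frac1{\eps^2}\int_\Omega\sH(t)\,dx+\cD(t)\le\frac1{\eps^2}\int_\Omega\sH(0)\,dx,\\
\cD(t):=\frac1{\eps^4\kappa}\int_0^t\!\!\int_\Omega D+\frac\alpha{\eps^3}\int_0^t\!\!\int_\Sigma\sE.
\end{gathered}
\end{equation}
A \emph{DiPerna--Lions solution} is a weak $L^1$ limit, on bounded time intervals, of solutions of orders $N_k\to\infty$ with the same datum. We allow $N_k=\infty$, so classical solutions are included.

Such solutions exist globally for every datum of finite entropy (Section \ref{ss-exist}). The compactness theorem of \cite{DL} and the trace theory of \cite{Mis} are local in $x$. They show that these limits are renormalized solutions in $\Omega$ and satisfy \eqref{BC} in the usual relaxed form. Our proofs do not use these last two facts.

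\subsection{Main results}
Let
\[
\mathcal H=\Big\{u\in L^2(\Omega;\R^3):\int_\Omega u\cdot\nabla p=0\text{ for all }p\in H^1(\Omega)\Big\}
\]
be the space of divergence-free fields tangent to $\Sigma$. The data are \emph{well prepared} for $u^{in}\in\mathcal H$ if
\begin{equation}\label{data}
m_\eps(0)\to u^{in}\ \text{ in distributions},\qquad\eps^{-2}\int_\Omega\sH(0)\,dx\to\tfrac12\|u^{in}\|_2^2.
\end{equation}
An example is $F^{in}_\eps=\mu(v-\eps u^{in}_\eps(x))$ with $u^{in}_\eps\to u^{in}$ in $L^2$. One may take $u_\eps^{in}\in C_c^\infty(\Omega)$.

We consider sequences with $\eps\to0$, $\kappa\to0$ and $\alpha/\eps\to\Lambda\in[0,\infty]$, in any one of the following cases:
\begin{itemize}
\item[(A)] $\Lambda<\infty$, with no condition on the rate at which $\kappa\to0$;
\item[(B)] $\kappa\ge\eps^{1/10}$;
\item[(C)] $\kappa\ge\eps$, and the $F_\eps$ are solutions of order $\infty$ with $|F_\eps-\mu|\le\eps^{3/5}\vv^{-2}\sqrt\mu$.
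\end{itemize}
Cases (A) and (B) make no assumption on the solutions. Case (C) contains the scaling of \cite{JWWZ}, for solutions of the size produced by Hilbert expansions. In all cases the entropy bound implies that $m_\eps$ has limit points in the sense of distributions.

For the plate, let $U$ be the orthogonal projection of $e_3$ onto $\mathcal H$. This is the potential flow past the plate. It is a steady Euler solution of finite energy, smooth up to the faces away from the edges, and it exerts no drag.

\begin{theorem}[Failure of the Euler limit]\label{T1}
Let $\Sigma$ be the plate, and let $F_\eps$ be DiPerna--Lions solutions with data well prepared for $U$. Assume {\rm(A)}, {\rm(B)} or {\rm(C)}. Let $u$ be any limit point of $m_\eps$, and let
\[
I(t)=\int_\Omega(U-u(t))\cdot e_3\,dx
\]
be the momentum transferred to the plate. Then
\begin{equation}\label{drag}
c\,t^{2/3}\le I(t)\le C\,t^{2/3}\quad\text{for a.e. }t\in(0,T_0),\qquad\liminf_{t\to\infty}\frac1t\int_0^tI\ge c.
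\end{equation}
The constants $c,C>0$ are absolute, and $T_0>0$ depends only on $\Lambda$. In particular, no subsequence of $m_\eps$ converges to $U$ in distributions on any interval $(0,T)$.
\end{theorem}

This follows from a result on arbitrary data. Cut the torus along $x_3=0$. A \emph{test field} is a smooth divergence-free field $V$ on $[0,T]\times\T^2\times[0,1]$ such that $V_3=0$ on both faces of $\Sigma$, and such that the traces of $V$ at $x_3=0$ and $x_3=1$ agree outside $\Sigma$.

\begin{theorem}[Wall law]\label{T2}
Let $\Sigma$ be the plate or the channel, and let $F_\eps$ be DiPerna--Lions solutions with data well prepared for some $u^{in}\in\mathcal H$. Assume {\rm(A)}, {\rm(B)} or {\rm(C)}. Every limit point $u$ of $m_\eps$ belongs to $L^\infty(\R_+;\mathcal H)$, and
\[
e(t):=\tfrac12\|u^{in}\|_2^2-\tfrac12\|u(t)\|_2^2\ge0.
\]
For every test field $V$ and a.e. $t\in(0,T)$,
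\begin{multline}\label{law}
\Big|\int_\Omega u(t)\cdot V(t)-\int_\Omega u^{in}\cdot V(0)-\int_0^t\!\!\int_\Omega(u\cdot\p_tV+u\otimes u:\nabla V)\Big|\\
\le C\int_0^t\|\nabla V\|_\infty\,e\,ds+C\begin{cases}e(t)^{2/3}\|V\|_{L^3((0,t)\times\Sigma)},&\Lambda=\infty,\\(\Lambda e(t))^{1/2}\|V\|_{L^2((0,t)\times\Sigma)},&\Lambda<\infty,\end{cases}
\end{multline}
with an absolute constant $C$.
\end{theorem}

\begin{corollary}\label{C1}
In Theorem \ref{T2}, let $\Sigma$ be the channel and let $\alpha\in(0,1]$ be fixed. If the Euler equations have a smooth solution $u^E$ on $[0,T]$ with datum $u^{in}$, then for a.e. $t<T$
\[
\|u(t)-u^E(t)\|_2^2+e(t)\le C\exp\Big(C\int_0^t\|\nabla u^E\|_\infty\Big)\int_0^t\!\!\int_\Sigma|u^E|^3.
\]
\end{corollary}

\begin{remark}
Theorem \ref{T1} covers diffuse reflection, $\alpha=1$. It also covers specular reflection, $\alpha=0$, so the convergence theorem of \cite{BGP} does not extend to potential flows past sharp edges.
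\end{remark}

\begin{remark}
Three questions are not settled here. First, for $\alpha\gg\eps$ and $\kappa<\eps^{1/10}$ we have only the conditional case {\rm(C)}. Second, we do not identify $u$, which may be another weak Euler solution, carrying a vortex sheet. Third, the edges are essential: we do not decide whether the limit can fail for a smooth Euler flow in a smooth domain.
\end{remark}

\subsection{Sketch of ideas and novelties}
At distance $\varrho$ from an edge, $U$ has size $\varrho^{-1/2}$. It is classical that this singularity produces a suction force concentrated at the edge and parallel to the plate \cite{Bat}. A flat plate can exchange tangential momentum with the gas only through friction. By \eqref{law}, friction costs energy, so the flow cannot remain close to $U$.

The main work is to prove \eqref{law} when $\Lambda=\infty$. The boundary estimate of \cite{BGP} then loses a factor $(\alpha/\eps)^{1/2}$. We use Kato's corrector \cite{Kato}, with a thickness adapted to the slip velocity so as to reach the cubic form of \cite{VY}. Two kinetic difficulties arise. The entropy production does not control the gradient of the bulk velocity. Moreover, a weak solution might concentrate all of its relative entropy inside the layer, and the qualitative equi-integrability theory of Golse and Saint-Raymond \cite{GSR} gives no rate to compare with its width. We use three ingredients.
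\begin{enumerate}
\item We apply Serre's compensated integrability \cite{Serre} to the mass--momentum tensor of a quantity comparable to $(\sqrt F-\sqrt\mu)^2$, whereas \cite{Serre} uses $F$ itself. Collisions prevent this tensor from degenerating. This gains a power of $\eps$ on the set where $F$ is far from $\mu$.
\item That estimate does not control the mass of very dense, very cold regions. We show that their interaction with the surrounding gas is controlled nevertheless (Lemma \ref{L-dense}).
\item We prove a Korn inequality for the transport operator with a source in $L^2+L^1$ (Lemma \ref{L-korn}). It uses the boundary condition only on part of the boundary, so it applies at the edges.
\end{enumerate}
The square-root fluctuation and the relaxation estimates of Section \ref{ss-near} follow the ideas of \cite{SR,GSR}.

\subsection{Organization of this paper}
Section \ref{S2} contains estimates at a fixed point $(t,x)$. Section \ref{S3} constructs the solutions and proves the gain of integrability. Section \ref{S4} estimates the friction and proves Theorem \ref{T2} and Corollary \ref{C1}. Section \ref{S5} proves Theorem \ref{T1}.

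\section{Estimates in the velocity variable}\label{S2}
Here $F=F(v)\ge0$ has $\sH<\infty$, $\|\cdot\|$ is the $L^2_v$ norm, and all constants are absolute. For small $\eps$ set
\[
R=10|\log\eps|^{1/2},\qquad\chi=\one_{|v|\le R},\qquad\cX=\{v:G(v)>2\text{ or }|v|>R\}.
\]
Young's inequality $zy\le(z\log z-z+1)+e^y$, with $y=\vv^2/4$, gives
\begin{equation}\label{tail}
\int_{|v|>s}\vv^2(F+\mu)\,dv\lesssim\sH+e^{-s^2/8}\quad(s\ge0).
\end{equation}
Note that $e^{-R^2/8}\le\eps^{10}$.

\subsection{States near equilibrium}\label{ss-near}
Let $P$ be the orthogonal projection onto the span of $\sqrt\mu$, $v\sqrt\mu$, $|v|^2\sqrt\mu$. Write $r^\perp=r-Pr$, $r_0=\int r\sqrt\mu\,dv$ and $\tilde r=r-r_0\sqrt\mu$.

\begin{lemma}\label{L-relax}
We have
\begin{align}
\|r^\perp\|&\lesssim\sqrt{D_0}+a,\label{rel1}\\
\|r^\perp\|&\lesssim\sqrt{D_0}+\|\tilde r\|^2\quad\text{if }a\le\tfrac14,\label{rel2}\\
\int_\cX(F+\mu)\,dv&\lesssim D_0+a^2+\eps^{10}.\label{exc}
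\end{align}
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{dexp}
d=\big(\sqrt{\mu'}\,r_*'+r'\sqrt{\mu_*'}-\sqrt\mu\,r_*-r\sqrt{\mu_*}\big)+(r'r_*'-rr_*).
\end{equation}
The linearized operator with kernel $B_0$ has a spectral gap \cite{BM}. This means that the first bracket has norm at least $c\|r^\perp\|$ in $L^2(B_0\,d\sigma\,dv\,dv_*)$. The second has norm at most $2a$. This proves \eqref{rel1}. For \eqref{rel2}, expand instead $\sqrt F=(1+r_0)\sqrt\mu+\tilde r$ and use $|r_0|\le\frac12$.

Where $G>2$ we have $r\gtrsim\sqrt\mu$. Distinguishing whether or not $|Pr|\le r/2$, we get $F+\mu\lesssim r^2\lesssim(r^\perp)^2+(Pr)^4/\mu$ there. Where $|v|>R$, use $F+\mu\lesssim(r^\perp)^2+(Pr)^2+\mu$. Since $|Pr|\lesssim\sqrt a\,\vv^2\sqrt\mu$, integration gives \eqref{exc}.
\end{proof}

\begin{lemma}\label{L-stress}
Let $u_F=\rho^{-1}\int vF\,dv$, with $u_F=0$ if $\rho=0$. Then
\[
\Big|\int A(v-u_F)F\,dv\Big|\lesssim\sH-\tfrac12\rho|u_F|^2+\sqrt D.
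\]
\end{lemma}
\begin{proof}
The quantity $\sH-\frac12\rho|u_F|^2\ge0$ is the entropy relative to $\mu(\cdot-u_F)$. By translation we may assume $u_F=0$. Put $s^{-2}=\sH+\sqrt D$. If $s\le1$, the claim follows from $\int\vv^2F\lesssim\sH+1$.

If $s>1$, then $\rho\le4$, so $D_0\le2D$ and $\|r^\perp\|\lesssim s^{-2}$. Now $\int AF=2\int A\sqrt\mu\,r^\perp+\int Ar^2$. Splitting at $|v|=s$ and using \eqref{tail},
\[
\int|v|^2r^2\lesssim a+s^2\|r^\perp\|^2+\sH+e^{-s^2/8}\lesssim s^{-2}.\qedhere
\]
\end{proof}

\subsection{States far from equilibrium}
Let $\varphi(z)=\frac14(z-1)^2$ for $z\le3$ and $\varphi(z)=z-2$ for $z\ge3$. This $C^1$ function is comparable to $(\sqrt z-1)^2$. Define
\begin{gather*}
\Phi=\chi\varphi(G)+(1-\chi)(G+1),\qquad b=\int\vv^2\Phi\mu\,dv,\\
\bM=\int(1,v)\otimes(1,v)\,\Phi\mu\,dv,\qquad\Theta=(\det\bM)^{1/3}.
\end{gather*}
The indices of $\bM$ run from $0$ to $3$. We have $\Phi\mu\gtrsim r^2$ and, by \eqref{tail},
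\begin{equation}\label{b}
a+\int_\cX\vv^2(F+\mu)\,dv\lesssim b\lesssim R^2\sH+\eps^{10}.
\end{equation}
Let $\lambda$ be the infimum of $\int l^2r^2dv$ over affine functions $l(v)$ with $|\nabla l|=1$. The Schur complement of $\bM_{00}$ in $\bM$ is the centered second moment of $\Phi\mu$, so its eigenvalues are at least $c\lambda$. Hence
\begin{equation}\label{schur}
\Theta\gtrsim a^{1/3}\lambda.
\end{equation}

We shall use the following fact. For fixed $v,v_*$, each of $l(v')$ and $l(v_*')$ is uniformly distributed under $d\sigma$ on an interval of length $|v-v_*|$. Thus, for a slab $S=\{|l|\le\delta\}$,
\begin{equation}\label{arch}
\int\one_{\{v'\in S\text{ or }v'_*\in S\}}\,d\sigma\le\frac{4\delta}{|v-v_*|}.
\end{equation}

\begin{lemma}\label{L-slab}
$\min(a^{4/3},a^{1/3})\lesssim D_0+\Theta$.
\end{lemma}
\begin{proof}
Fix $l$ and let $S=\{|l|\le\delta\}$ with $\delta=1/100$. Let $\mathcal C$ be the set of collisions with $v\in S$, $|l(v_*)|\ge16\delta$ and $v',v'_*\notin S$. On $\mathcal C$ we have $B_0\ge15\delta$, and the set $\{|l|\ge16\delta\}$ has $\mu$-measure at least $\frac12$. By \eqref{arch},
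\[
\int_Sr^2\,dv\lesssim\iiint_{\mathcal C}B_0\,r^2\mu_*.
\]
Solve \eqref{dexp} for $r\sqrt{\mu_*}$. Apart from $d$, each resulting term contains a factor $r$ evaluated outside $S$. The right side is therefore $\lesssim D_0+(1+a)\int_{S^c}r^2$. Since $\int_{S^c}r^2\lesssim\int l^2r^2$, we obtain $a\lesssim D_0+(1+a)\lambda$.

Thus either $a\lesssim D_0$ or $\lambda\gtrsim\min(a,1)$. In the first case use $\min(a^{4/3},a^{1/3})\le a$. In the second use \eqref{schur}.
\end{proof}

\begin{lemma}\label{L-dense}
Let $F^\flat=F\one_{G\le3}$. Then
\[
J_0:=\iint B_0F^\flat F_*\,dv\,dv_*\lesssim\rho^{3/4}+D_0+\Theta.
\]
\end{lemma}
\begin{proof}
Since $J_0\le3\rho$, we may assume that $\rho$ is large. Put $s=\rho^{-1/6}$. The absolute constant $\eta\le\frac12$ is chosen in Case 1.

\emph{Case 1: the mass of $F$ outside some ball $B(u,s)$ is at most $\eta\rho$.} Let
\[
k(v)=\min(|v-u|,1),\qquad\nu(y)=\int_{|v-u|\ge y}kF\,dv.
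\]
For $y\ge8s$, let $\mathcal C$ be the set of collisions with
\[
|v-u|\ge y,\qquad|v_*-u|\le s,\qquad|\sigma\cdot(v-v_*)|\le\tfrac12|v-v_*|.
\]
On $\mathcal C$ we have $|v-v_*|\ge\frac78|v-u|$, so $\iiint_{\mathcal C}B_0Y\gtrsim\rho\nu(y)$. Also $v'$ and $v'_*$ are at distance at least $\frac12|v-v_*|$ from $v_*$, hence at least $y/4$ from $u$. As $B_0\le k(v')+k(v'_*)$, we get $\iiint_{\mathcal C}B_0X\le2\eta\rho\,\nu(y/4)$. From $Y\le2d^2+2X$ it follows that
\[
\rho\nu(y)\le C_1D_0+C_1\eta\,\rho\nu(y/4),
\]
with $C_1$ independent of $\eta$.

Choose $\eta$ with $C_1\eta\le4^{-24}$. Iterate from $y=\sqrt s$ until the radius falls below $8s$. The number $j$ of steps satisfies $4^{-j}\lesssim\sqrt s=\rho^{-1/12}$. Since $\nu\le\rho$, we find $\rho\nu(\sqrt s)\lesssim D_0+1$.

In $J_0$, the region $|v-u|<\sqrt s$ contributes $O(\rho s^{3/2})=O(\rho^{3/4})$, because $F^\flat$ is bounded. Elsewhere $B_0\le2k(v)+k(v_*)\one_{|v_*-u|\ge\sqrt s}$, so the contribution is $O(\rho\nu(\sqrt s))$.

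\emph{Case 2: there is no such ball.} Then $\iint_{|v-v_*|\ge s}FF_*\ge\eta\rho^2$. Let $S=\{|l|\le s/8\}$, and integrate $Y\le2d^2+2X$ over the collisions with $|v-v_*|\ge s$ and $v',v'_*\notin S$. By \eqref{arch},
\[
\tfrac12\eta\rho^2\le2D_0/s+2\Big(\int_{S^c}F\,dv\Big)^2.
\]
Either $D_0\gtrsim s\rho^2\ge\rho$, or $\int_{S^c}F\gtrsim\rho$ for every $l$. In the latter case, $r^2\ge F/2-\mu$ gives $a\gtrsim\rho$ and $\lambda\gtrsim s^2\rho$, so $\Theta\gtrsim\rho^{4/3}s^2=\rho$. In both cases $J_0\lesssim D_0+\Theta$.
\end{proof}

\subsection{Splitting of the collision operator}
Let $\mathcal G$ be the set of collisions with none of the four velocities in $\cX$. Put $\mathcal K=\{v:G\le3,\ |v|\le R\}$, $Z=\min(X,Y)$ and
\[
Q^g=2\iint B_N\,d\sqrt Z\,\one_{\mathcal G}\,d\sigma\,dv_*,\qquad J=\iiint B_NZ\,\one_{\mathcal K}(v)\one_{\mathcal G^c}.
\]

\begin{lemma}\label{L-split}
The function $Q^g$ vanishes on $\cX$, and $\int(1,v)Q^g\,dv=0$. Moreover,
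\[
\int\frac{|Q^g|^2}{\vv\mu}\,dv\lesssim D,\qquad\int_{\mathcal K}|Q_N-Q^g|\,dv\lesssim D+\sqrt{DJ},\qquad J\lesssim\int_\cX\vv(F+\mu)\,dv.
\]
\end{lemma}
\begin{proof}
The set $\mathcal G$ and the function $Z$ are invariant under all collision symmetries. The function $d$ is invariant under exchange of the two particles, and odd under exchange of primed and unprimed velocities. This gives the conservation laws.

The first bound follows from the Cauchy--Schwarz inequality, since $Z\le4\mu\mu_*$ on $\mathcal G$. The second follows from $X-Y=d|d|+2d\sqrt Z$. For the third, if $v_*\in\cX$ use $Z\le3\mu F_*$. If not, then $Z\le6\mu\mu_*=6\mu'\mu'_*$ and one of $v,v',v'_*$ lies in $\cX$.
\end{proof}

\section{Solutions and their gain of integrability}\label{S3}

\subsection{Existence and conservation laws}\label{ss-exist}
A free particle meets the plane $x_3=0$ at time intervals $\eps/|v_3|$. Its speed changes only at diffuse reflections, where its velocity is drawn afresh. The number of these reflections is therefore dominated by a renewal process. Hence free transport with \eqref{BC} defines a positive semigroup on $L^1$ which preserves the mass and $\mu$, and is locally bounded on $L^1(\vv^2)$.

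For $N<\infty$, the map $Q_N$ is Lipschitz on nonnegative $L^1$ functions, has loss frequency at most $N^2$, and conserves energy. Duhamel's formula gives a unique global nonnegative solution.

Testing the equation in the slab $0<x_3<1$ with $(1-2x_3)\vv\operatorname{sgn}v_3$ shows that the traces on $x_3=0,1$ are integrable with weight $\vv|v_3|$. This holds for every solution of order $N\le\infty$. The local conservation laws of mass and momentum thus hold up to the boundary. The chain rule for $C^1$ functions of $G$ with bounded derivative holds along characteristics.

To prove \eqref{ent} for $N<\infty$, truncate $G^{in}$ to $[\delta,1/\delta]$ and divide $B_N$ by $1+\delta(G+G_*+G'+G'_*)$. The modified solution has $G$ bounded above and below on bounded time intervals. So the usual proof of the $H$-theorem applies, with $(X-Y)\log(X/Y)\ge4d^2$ in the interior and convexity at the wall. The entropy bound makes these solutions equi-integrable, so the modification of $Q_N$ tends to zero in $L^1$ as $\delta\to0$. By Lipschitz stability, the solutions and their traces converge in $L^1$ and $L^1(|v_3|)$ respectively. Fatou's lemma gives \eqref{ent}. Finally, \eqref{ent} gives weak compactness as $N\to\infty$.

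Now let $F_\eps$ be as in Theorem \ref{T2}, with $m_\eps\to u$. By a diagonal argument, there are solutions of orders $N_\eps\ge1/\eps$ with the same data whose momenta also converge to $u$. In case (C) we keep the given solutions. \emph{From now on, $F$ is a solution of order $N\ge1/\eps$.}

In the rest of this section, constants may depend on $T$ and $u^{in}$, and $\iint$ means $\int_0^T\int_\Omega dx\,dt$. By \eqref{ent} and \eqref{b},
\begin{equation}\label{basic}
\sup_t\int_\Omega a\lesssim\eps^2,\quad\sup_t\int_\Omega b\lesssim R^2\eps^2,\quad\iint D\lesssim\eps^4\kappa,\quad\alpha\int_0^T\!\!\int_\Sigma\sE\lesssim\eps^3.
\end{equation}

\subsection{Fluxes at the wall}
\begin{lemma}\label{L-wall}
Let $\Psi(z,v)$ be even in $v_3$. Assume $|\p_z\Psi|\lesssim1$ for all $v$, and $|\p_z\Psi|\lesssim|\sqrt z-1|$ for $|v|\le R$. Then on $\Sigma$
\[
\Big|\int(1,\bar v)(v\cdot n)\Psi(G,v)\mu\,dv\Big|\lesssim\alpha R\big(\sE+\sqrt\sE\,|\sqrt{\bar G}-1|\big)+\alpha\eps^{10}\bar G.
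\]
\end{lemma}
\begin{proof}
By \eqref{BC}, the integral equals $\int_+(1,\bar v)[\Psi(G,v)-\Psi((1-\alpha)G+\alpha\bar G,v)]\,d\gamma$. Let $y=\max(|\sqrt G-1|,|\sqrt{\bar G}-1|)$. For $|v|\le R$, the bracket is bounded by a multiple of
\[
\alpha|G-\bar G|\min(y,1)\lesssim\alpha|\sqrt G-\sqrt{\bar G}|\,y.
\]
Now use $y\le|\sqrt G-\sqrt{\bar G}|+|\sqrt{\bar G}-1|$ and \eqref{hell}. For $|v|>R$, the bracket is $O(\alpha(G+\bar G))$. Young's inequality applied to $G/\bar G$, as in \eqref{tail}, bounds this part by $C\alpha(\sE+\eps^{10}\bar G)$.
\end{proof}

\subsection{Compensated integrability}
We use the following form of \cite[Theorem 2.3]{Serre}. If $\mathbf K$ is an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, and its row-wise divergence is a finite measure, then
\begin{equation}\label{serre}
\int_{\R^4}(\det\mathbf K)^{1/3}\le C\,\|\operatorname{Div}\mathbf K\|_{\mathcal M}^{4/3}.
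\end{equation}
The local $L^{4/3}$ hypothesis in \cite{Serre} is removed by mollification and Fatou's lemma.

\begin{proposition}\label{P-gain}
For all $\kappa\le1$ and $\alpha\in[0,1]$,
\begin{equation}\label{gain}
\iint\Theta\lesssim R^6\eps^{8/3}\kappa^{-2/3},\qquad\alpha\int_0^T\!\!\int_\Sigma(\sqrt{\bar G}-1)^2\lesssim R^3\eps^2\kappa^{-1/2}.
\end{equation}
\end{proposition}
\begin{proof}
Use the time $s=t/\eps$. The function $\theta=1-\p_G\Phi=\chi(1-\varphi'(G))$ is bounded and supported in $\mathcal K$. Outside $\cX$ it satisfies $|\theta-1|\lesssim|\sqrt G-1|$. Both $Q_N$ and $Q^g$ conserve mass and momentum. Hence, in $\Omega$,
\[
-\eps\kappa\operatorname{Div}_{s,x}\bM=\int(1,v)\theta Q_N=\int(1,v)\theta(Q_N-Q^g)+\int(1,v)(\theta-1)Q^g.
\]
By Lemma \ref{L-split} and \eqref{b}, the right side is $O(R^2(D+\sqrt{Db}))$.

Consider the windows $j<s<j+1$ for integers $0\le j\le T/\eps$. Put
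\[
d_j=\eps^{-1}\big(\cD((j+1)\eps)-\cD(j\eps)\big),\qquad K_j=R^3\eps^2\kappa^{-1/2}(1+\sqrt{d_j}).
\]
Then $\eps\sum d_j\lesssim1$. On the $j$-th window, with respect to $ds$, the integral of $D$ is $\eps^4\kappa d_j$, and that of $\alpha\sE$ is at most $\eps^3d_j\lesssim\eps^2$ (the first equality being an upper bound when the wall contributes to $d_j$). By \eqref{basic}, the $L^1$ norm of $\operatorname{Div}\bM$ on $(j,j+1)\times\Omega$ is $O(K_j)$. So is the $L^1_x$ norm of $\bM$ at each time.

Test the last row of $\operatorname{Div}\bM$ in the slab with $1-2x_3$. Both boundary terms have the same sign, and we obtain
\[
\int_j^{j+1}\!\!\int_\Sigma\bM_{33}\lesssim K_j.
\]
Next, integrate $(\sqrt{\bar G}-1)^2\le2(\sqrt G-1)^2+2(\sqrt G-\sqrt{\bar G})^2$ against $v_3^2\mu$ over the outgoing velocities with $|v|\le1$. This gives $(\sqrt{\bar G}-1)^2\lesssim\bM_{33}+\sE$. Summing over $j$ proves the second bound.

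Lemma \ref{L-wall}, applied to $\Phi$, now shows that all components of the normal flux of $\bM$ on $(j,j+1)\times\Sigma$ are $O(RK_j)$ in $L^1$. Extend $\bM$ by zero outside the window, lift it periodically to $\R^3$, and multiply it by a fixed cutoff equal to $1$ on a period cell. The divergence of the resulting tensor has total mass $O(RK_j)$, including the parts carried by $\Sigma$ and by $s=j,j+1$. By \eqref{serre},
\[
\iint\Theta\lesssim\eps\sum_j(RK_j)^{4/3}\lesssim R^6\eps^{8/3}\kappa^{-2/3}\,\eps\sum_j(1+d_j).\qedhere
\]
\end{proof}

Call a function $\mathcal N(t,x)\ge0$ \emph{negligible} if $\iint\mathcal N\lesssim\eps^{2+c}\kappa$ for some $c>0$. This property is preserved under multiplication by powers of $R$. In cases (B) and (C), $D$ and the constant $\eps^{10}$ are negligible.

\begin{proposition}\label{P-neg}
In cases {\rm(B)} and {\rm(C)}, $\min(a,1)^2$ and $J$ are negligible.
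\end{proposition}
\begin{proof}
In case (B), \eqref{gain} gives $\iint(\Theta+D)\lesssim R^6\eps^{13/5}$. By Lemma \ref{L-slab},
\[
w\min(a^{4/3},a^{1/3})\lesssim\Theta+D.
\]
Where $w<\frac12$, we have $\rho>1/\eps$ and so $1\lesssim\eps a$. Thus $\min(a,1)^2\lesssim\Theta+D+\eps a$. Its integral is $O(R^6\eps^{13/5})$, so it is negligible.

Let $L=\eps^{-9/80}\ge R$. Where $a\le1$, we have $D_0\le2D$. Splitting the last bound of Lemma \ref{L-split} at $|v|=L$, and using \eqref{exc} and \eqref{b}, gives
\[
J\lesssim L(D+a^2+\eps^{10})+b/L.
\]
Where $a>1$, use $Z\one_{\mathcal K}\le F^\flat F_*$, and note that $B_N\le2LwB_0$ for $|v|,|v_*|\le L$. By Lemma \ref{L-dense} and $\rho\lesssim a$,
\[
J\lesssim LwJ_0+b/L\lesssim L(wa^{3/4}+D+\Theta)+b/L.
\]
H\"older's inequality gives
\[
\iint_{a>1}wa^{3/4}\le\Big(\iint_{a>1}wa^{1/3}\Big)^{3/8}\Big(\iint a\Big)^{5/8}\lesssim R^3\eps^{2+9/40}.
\]
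Altogether, $\iint J\lesssim R^6\eps^{2+9/80}\le R^6\eps^{2+1/80}\kappa$.

In case (C), $a\le\int(F-\mu)^2/\mu\lesssim\eps^{6/5}$, so $\iint a^2\lesssim\eps^{2+1/5}\kappa$. Since $F\lesssim\sqrt\mu$, Lemma \ref{L-split} and \eqref{exc} give $J\lesssim R(D+a^2+\eps^{10})$.
\end{proof}

\section{Uniform estimates for the wall friction}\label{S4}
The friction on a face of $\Sigma$ is the tangential vector
\[
\tau=\frac1{\eps^2}\int\bar v\,(v\cdot n)F\,dv=\frac\alpha{\eps^2}\int_+\bar v\,G\,d\gamma.
\]
In this section the constants are absolute, except those inside negligible or $o(1)$ terms.

\subsection{The renormalized fluctuation}
Fix a smooth $\beta$ with $\beta(z)=z-1$ for $z\le2$, $0\le\beta'\le1$, and $\beta'=0$ for $z\ge3$. Define
\[
f=\eps^{-1}\chi\beta(G),\qquad\hat\tau=\eps^{-1}\int\bar v\,(v\cdot n)f\mu\,dv.
\]
Let $\|\cdot\|_\mu$ be the norm of $L^2(\mu\,dv)$. Write $\tilde f$ for $f$ minus its $\mu$-average, and $f^\perp$ for its component orthogonal to $1,v,|v|^2$.

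The function $\phi(y)=\beta((1+y)^2)$ has bounded first and second derivatives, $\phi(0)=0$ and $\phi'(0)=2$. Since $\eps f=\chi\phi(r/\sqrt\mu)$, we have
\begin{equation}\label{f0}
|f|\lesssim\eps^{-1},\qquad\|f\|_\mu^2\lesssim\eps^{-2}a,\qquad\int_+\chi\,|f-\eps^{-1}\beta(\bar G)|^2d\gamma\lesssim\eps^{-2}\sE.
\end{equation}

\begin{lemma}\label{L-f}
Assume {\rm(B)} or {\rm(C)}. Then $(\eps\p_t+v\cdot\nabla_x)f=S_1+S_2$, where
\begin{equation}\label{f1}
\int vS_1\mu\,dv=0,\qquad\int_{|v|\le1}S_1^2\,dv\lesssim\frac D{\eps^4\kappa^2},\qquad\iint\!\!\int\vv|S_2|\mu\,dv=o(\eps).
\end{equation}
There is a negligible $\mathcal N$ such that
\begin{equation}\label{f2}
\|f^\perp\|_\mu^2\le\eps^{-2}\mathcal N,\qquad\Big|\frac1\eps\int Af\mu\,dv\Big|\lesssim\eps^{-2}\sqrt D+\|\tilde f\|_\mu^2+\eps^{-2}\mathcal N.
\end{equation}
Finally, $\tau-\hat\tau\to0$ in $L^1((0,T)\times\Sigma)$.
\end{lemma}
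\begin{proof}
Take $S_1=Q^g/(\eps^2\kappa\mu)$ and $S_2=\chi\beta'(G)(Q_N-Q^g)/(\eps^2\kappa\mu)$. The equation holds because $\chi\beta'(G)=1$ outside $\cX$. Lemma \ref{L-split} gives the first two statements of \eqref{f1}. With Proposition \ref{P-neg}, it bounds the last integral by
\[
CR(\eps^2\kappa)^{-1}\big(\eps^4\kappa+(\eps^4\kappa\cdot\eps^{2+c}\kappa)^{1/2}\big)=o(\eps).
\]

Where $a>\frac14$, \eqref{f2} follows from $|\eps f|\lesssim1\lesssim\min(a,1)^2$. So let $a\le\frac14$, in which case $D_0\le2D$. If $y=y_1+y_2$, then
\[
|\phi(y)-2y|\lesssim\min(|y|,y^2)\lesssim y_1^2+|y_2|.
\]
Apply this to $r=Pr+r^\perp$ for $|v|\le R$, and use \eqref{exc} for $|v|>R$. We get
\begin{equation}\label{fr}
\|\eps f\sqrt\mu-2r\|^2\lesssim D+a^2+\eps^{10}.
\end{equation}
With \eqref{rel1}, this proves the bound on $f^\perp$.

By rotational symmetry, $\chi A$ is orthogonal to $1,v,|v|^2$. Expanding $\phi$ to first order at $r_0$ therefore gives
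\[
\eps\Big|\int Af\mu\,dv\Big|\lesssim\|r^\perp\|+\int\chi|v|^2\tilde r^2\,dv\lesssim\|r^\perp\|+\|\tilde r\|^2+R^2\|r^\perp\|^2.
\]
Use \eqref{rel2} for the first term, \eqref{fr} for $\|\tilde r\|^2$, and \eqref{rel1} for the last term. This proves \eqref{f2}.

Finally, apply Lemma \ref{L-wall} with $\Psi=z-\chi\beta(z)$. By \eqref{basic} and \eqref{gain},
\[
\|\tau-\hat\tau\|_{L^1}=O\big(R^3(\eps+\eps^{1/2}\kappa^{-1/4})\big),
\]
which tends to zero since $\kappa\ge\eps$.
\end{proof}

\subsection{A kinetic Korn inequality}
In variables $(s,y)\in\R\times\R^3$, let $\mathcal T=\p_s+v\cdot\nabla_y$ and
\begin{gather*}
\mathfrak B=(0,1)\times(-3,3)^2\times(0,1),\qquad W=(0,1)\times(-1,1)^2\times\{0\},\\
\Gamma=\{|v|\le1,\ v_3\le-\tfrac12\}.
\end{gather*}

\begin{lemma}\label{L-korn}
Let $|f|\le K$ and $\mathcal Tf=S_1+S_2$ in $\mathfrak B\times\{|v|\le1\}$. For any function $\bar f$ on $W$ which is independent of $v$,
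\[
\int_{\mathfrak B}\|\tilde f\|_\mu^2\lesssim\int_{\mathfrak B}\|f^\perp\|_\mu^2+\int_{\mathfrak B}\int_{|v|\le1}(S_1^2+K|S_2|)+\int_W\int_\Gamma|f-\bar f|^2.
\]
\end{lemma}
\begin{proof}
Denote the right side by $\mathfrak e^2$.

\emph{Step 1: removal of $S_2$.} For $|v|\le1$, consider the chords of $\mathfrak B$ in direction $(1,v)$, parametrized by $s$. Call a chord good if the integral of $|S_2|$ over it is at most $K$. On a good chord, let $g$ be the primitive of $S_2$ which vanishes at the entry point. On any other chord, let $g=f$. In both cases $g^2\le K\int_{\rm chord}|S_2|$. Hence $g$ is $O(\mathfrak e)$ in $L^2(\mathfrak B\times\{|v|\le1\})$ and in $L^2(W\times\Gamma)$. Moreover, $\mathcal T(f-g)=S_1\one_{\rm good}$.

\emph{Step 2: interior estimate.} The function $p=f-f^\perp$ takes values in the span of $1,v,|v|^2$, and $\mathcal Tp$ is a cubic polynomial in $v$. For $|v|\le1$,
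\[
\mathcal Tp=S_1\one_{\rm good}+\mathcal T(g-f^\perp).
\]
So the coefficients of $\mathcal Tp$ are $O(\mathfrak e)$ in $H^{-1}(\mathfrak B)$.

The symbol $p\mapsto(\xi_0+\xi\cdot v)p$ is injective for every $(\xi_0,\xi)\in\mathbb C^4\setminus\{0\}$, because polynomials form an integral domain. We argue as in \cite{Smith}. By the Nullstellensatz, the ideal generated by the maximal minors of the symbol contains all monomials of some degree $k$. By Cramer's rule, each derivative of order $k$ of the coefficients of $p$ is then a linear combination of derivatives of order $k-1$ of those of $\mathcal Tp$.

Ne\v cas's inequality \cite{Nec} states that
\[
\|p\|_{H^{-j}}\lesssim\|\nabla p\|_{H^{-j-1}}+\|p\|_{H^{-j-1}}\quad(j=0,1,\dots)
\]
on a bounded Lipschitz domain. Iterating it gives $\|p\|_{L^2}\lesssim\|\mathcal Tp\|_{H^{-1}}+\|p\|_{H^{-1}}$. The kernel of $\mathcal T$ on such $p$ is a finite-dimensional space of polynomials in $(s,y,v)$. Since $L^2\subset H^{-1}$ is compact, there is $\pi$ in this kernel with $\|p-\pi\|_{L^2}\lesssim\mathfrak e$.

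\emph{Step 3: the wall.} Both $f-g-\pi$ and its image under $\mathcal T$ are $O(\mathfrak e)$ in $L^2(\mathfrak B\times\{|v|\le1\})$. Let $W'=W\cap\{s>\frac12\}$. Backward characteristics from $W'\times\Gamma$ remain in $\mathfrak B$ for time $\frac12$, so the trace of $f-g-\pi$ there is $O(\mathfrak e)$. Therefore $\|\pi-\bar f\|_{L^2(W'\times\Gamma)}\lesssim\mathfrak e$.

Suppose an element of the kernel is independent of $v$ on $W'\times\Gamma$. Then it equals $\pi_0(s-y_3/v_3,\bar y-y_3\bar v/v_3)$ for a polynomial $\pi_0$. Being a polynomial in $v$, it stays bounded as $v_3\to0$, so $\pi_0$ is constant. By equivalence of norms in finite dimension, our $\pi$ is within $O(\mathfrak e)$ of a constant. The same then holds for $f$.
\end{proof}

\subsection{The friction estimate}
\begin{proposition}\label{P-fric}
Assume {\rm(A)}, {\rm(B)} or {\rm(C)}. For every test field $V$ and every $\delta>0$,
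\[
\Big|\int_0^t\!\!\int_\Sigma\tau\cdot V\Big|\le C\delta\,\cD(t)+o(1)+C\int_0^t\!\!\int_\Sigma\begin{cases}\delta^{-2}|V|^3,&\Lambda=\infty,\\\Lambda\delta^{-1}|V|^2,&\Lambda<\infty.\end{cases}
\]
The term $o(1)$ is uniform for $t$ in compact subsets of $(0,T]$.
\end{proposition}
\begin{proof}
\emph{The case $\Lambda<\infty$.} Here we follow the idea of \cite{BGP}. Under the probability $\sqrt{2\pi}\,d\gamma$, the variable $\bar v$ is a standard Gaussian. The variational formula for relative entropy, applied to linear functions of $\bar v$, gives $|\int_+\bar vG\,d\gamma|\lesssim(\bar G\sE)^{1/2}$.

Let $\Pi_{33}=\int v_3^2F\,dv$. From $\bar G\le2G+2(\sqrt G-\sqrt{\bar G})^2$ we get $\bar G\lesssim\Pi_{33}+\sE$. Hence
\[
\Big|\int_0^t\!\!\int_\Sigma\tau\cdot V\Big|\lesssim\Big(\frac\alpha\eps\,\cD(t)\int_0^t\!\!\int_\Sigma\Pi_{33}|V|^2\Big)^{1/2}+\eps\|V\|_\infty\cD(t).
\]
By \eqref{hell} and \eqref{tail}, $F\to\mu$ in $L^\infty_tL^1(\vv^2dx\,dv)$. Test the third momentum equation in the slab with $(1-x_3)\eta(t,\bar x)$ and with $x_3\eta(t,\bar x)$, for smooth $\eta$. We find that, on each side of the plane $x_3=0$, $\int_0^t\int_{\T^2}\Pi_{33}\eta\to\int_0^t\int_{\T^2}\eta$. Since $\Pi_{33}\ge0$, we may let $\eta$ decrease to $|V|^2\one_\Sigma$. Young's inequality concludes.

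\emph{The case $\Lambda=\infty$.} Now (B) or (C) holds. Let $V^\pm$ be the tangential traces of $V$ on the two sides of the plane. Fix $\eta>0$. Take a smooth partition of unity $\theta_i(t,\bar x)$ subordinate to cubes $O_i$ of side $\eta$ whose doubles have bounded overlap. Keep only the cubes which meet $[0,T]\times\Sigma$.

For one such cube put
\[
\Upsilon_i=\eta+\sup_{O_i}(|V^+|+|V^-|),\qquad h=\delta\kappa/\Upsilon_i.
\]
Let $\vartheta(x_1)$ equal $1$ on $\Sigma$ and vanish at distance $h$ from it, with $|\vartheta^{(j)}|\lesssim h^{-j}$. For the channel take $\vartheta=1$. Fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. For $0<\pm x_3<\frac12$, define
\[
\psi=\Big(\vartheta\theta_iV^\pm\,\zeta'(x_3/h),\ -h\operatorname{div}_{\bar x}(\vartheta\theta_iV^\pm)\,\zeta(x_3/h)\Big).
\]
This field is divergence-free, equals $\theta_iV$ on $\Sigma$, and is continuous across the rest of the plane. Both $\psi$ and $\p_t\psi$ are bounded independently of $\eps$, and $|\nabla\psi|\lesssim\Upsilon_i/h$ for small $\eps$.

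Let $\mathcal L_i$ be the part of the support of $\psi$ with time in $(0,t)$. Its measure is at most $2h\omega_i$, where $\omega_i$ is the measure of the part of $O_i$ with time in $(0,t)$. Let $\cD_i$ be the part of the interior term of $\cD(t)$ whose $(t,\bar x)$ coordinates lie in the double of $O_i$. Then $\sum\cD_i\lesssim\cD(t)$.

Multiply the equation for $f$ by $\eps^{-1}(v\cdot\psi)\mu$ and integrate. The terms at times $0$ and $t$, and the term with $\p_t\psi$, are $O(\sqrt h)$ by \eqref{f0}. By \eqref{f1}, $S_1$ contributes nothing and $S_2$ contributes $o(1)$. Since $\operatorname{div}\psi=0$, Lemma \ref{L-f} gives
\begin{align}
\Big|\int_0^t\!\!\int_\Sigma\tau\cdot\theta_iV\Big|&=\Big|\int_{\mathcal L_i}\nabla\psi:\frac1\eps\int Af\mu\,dv\Big|+o(1)\notag\\
&\lesssim\frac{\Upsilon_i}h\Big((\kappa\cD_i\,h\omega_i)^{1/2}+\int_{\mathcal L_i}\|\tilde f\|_\mu^2\Big)+o(1).\label{kato}
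\end{align}
The negligible term disappears because $h$ is a fixed multiple of $\kappa$.

Rescale time by $\eps h$ and space by $h$, which multiplies $S_1$ and $S_2$ by $h$. On each side of the plane, cover $\mathcal L_i$ by copies of $\mathfrak B$ with bounded overlap, with time in $(0,t)$, and with $W$ contained in the wall. This is possible at the edges too, since $\mathfrak B$ extends two units beyond $W$. For small $\eps$, these boxes lie over the double of $O_i$. Apply Lemma \ref{L-korn} with $K=C/\eps$ and $\bar f=\beta(\bar G)/\eps$, and sum over the boxes. By \eqref{f0}--\eqref{f2},
\[
\int_{\mathcal L_i}\|\tilde f\|_\mu^2\lesssim o(\kappa)+\frac{h^2}\kappa\cD_i+\frac h\eps\,o(\eps)+h\,\frac\eps\alpha\,\cD(t)=\frac{h^2}\kappa\cD_i+o(h).
\]
The last equality uses $\Lambda=\infty$.

The right side of \eqref{kato} is therefore bounded by a multiple of
\[
(\delta^{-1}\Upsilon_i^3\omega_i\cD_i)^{1/2}+\delta\cD_i+o(1)\lesssim\delta\cD_i+\delta^{-2}\Upsilon_i^3\omega_i+o(1).
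\]
Sum over the finitely many $i$. Up to an error tending to zero with $\eta$, we have $\sum\Upsilon_i^3\omega_i\lesssim\int_0^t\int_\Sigma|V|^3$. Let $\eps\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2} and Corollary \ref{C1}}
Let $z=m/\sqrt\rho$, with $z=0$ where $\rho=0$. Then $\frac12|z|^2\le\eps^{-2}\sH$, and $\sqrt\rho\to1$ in $L^\infty_tL^2_x$. Hence $z\rightharpoonup u$ weakly-$*$ in $L^\infty_tL^2_x$, and $m\rightharpoonup u$ weakly in $L^1$. Likewise $m(0)\rightharpoonup u^{in}$ in $L^1$.

Conservation of mass gives $\int u\cdot\nabla p=0$ for every Lipschitz $p$ on the slab whose traces agree outside $\Sigma$. Such functions are dense in $H^1(\Omega)$, because the edges have zero capacity. So $u(t)\in\mathcal H$ for a.e. $t$.

Define
\[
e_\eps(t)=\eps^{-2}\int_\Omega\sH(0)-\int_\Omega z(t)\cdot u(t)+\tfrac12\|u(t)\|_2^2.
\]
By \eqref{data}, $e_\eps\rightharpoonup e$ weakly-$*$ in $L^\infty$. The entropy inequality \eqref{ent} can be rewritten as
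\begin{equation}\label{eeps}
\tfrac12\|z-u\|_2^2+\eps^{-2}\int_\Omega\big(\sH-\tfrac12\rho|u_F|^2\big)+\cD(t)\le e_\eps(t).
\end{equation}
All three terms on the left are nonnegative, so $e\ge0$.

Since $\operatorname{div}V=0$, conservation of momentum reads
\[
\Big[\int_\Omega m\cdot V\Big]_0^t=\int_0^t\!\!\int_\Omega\Big\{m\cdot\p_tV+\Big(z\otimes z+\frac1{\eps^2}\int A(v-u_F)F\,dv\Big):\nabla V\Big\}-\int_0^t\!\!\int_\Sigma\tau\cdot V.
\]
Write $z\otimes z=(z-u)\otimes(z-u)+(z\otimes u+u\otimes z-u\otimes u)$. The second part converges weakly to $u\otimes u$. By \eqref{eeps} and Lemma \ref{L-stress}, the first part and the term with $A$ contribute at most
\[
C\int_0^t\|\nabla V\|_\infty e_\eps\,ds+O(\sqrt\kappa).
\]
Bound the friction by Proposition \ref{P-fric}, using $\cD\le e_\eps$. Integrate the resulting upper and lower bounds against a nonnegative function in $C_c(0,T)$, and let $\eps\to0$.

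For a.e. $t$ and all rational $\delta>0$, we obtain \eqref{law} with its last term replaced by
\[
C\delta e(t)+C\delta^{-2}\|V\|_{L^3((0,t)\times\Sigma)}^3\qquad\text{or}\qquad C\delta e(t)+C\Lambda\delta^{-1}\|V\|^2_{L^2((0,t)\times\Sigma)}.
\]
Taking the infimum over $\delta$ proves Theorem \ref{T2}.

For the corollary, let $\mathcal E=e+\frac12\|u-u^E\|_2^2$. As $u^E$ conserves energy, $\mathcal E=\|u^{in}\|_2^2-\int u\cdot u^E$. Since $u\in\mathcal H$, the Euler equations give
\[
\int_\Omega(u\cdot\p_tu^E+u\otimes u:\nabla u^E)=\int_\Omega(u-u^E)\otimes(u-u^E):\nabla u^E.
\]
Thus \eqref{law} with $V=u^E$ yields
\[
\mathcal E(t)\le C\int_0^t\|\nabla u^E\|_\infty\mathcal E+\tfrac12\mathcal E(t)+C\int_0^t\!\!\int_\Sigma|u^E|^3.
\]
Gr\"onwall's inequality concludes. \qed

\section{The flow past the plate}\label{S5}

\subsection{The potential flow}
We have $U=e_3-\nabla p_0$ with $p_0\in H^1(\Omega)$. By uniqueness of the projection, $p_0$ is independent of $x_2$ and even in $x_1$. The local potential $x_3-p_0$ is harmonic and satisfies the Neumann condition on both faces.

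Near the right edge, write $\xi=x_1-\frac14+ix_3$ and $\varrho=|\xi|$. The map $\xi\mapsto\sqrt\xi$ sends the slit disc to a half disc and preserves the Dirichlet integral. By reflection, the potential is the real part of a convergent series $\sum c_j\xi^{j/2}$ with $i^jc_j$ real. Hence
\begin{equation}\label{edge}
U_1-iU_3=-ik\,\xi^{-1/2}+c_2+O(\varrho^{1/2}),\qquad k,c_2\in\R.
\end{equation}
Locally $U=(\p_3\Psi,0,-\p_1\Psi)$, where $\Psi$ vanishes on the plate and $|\nabla^j\Psi|\lesssim\varrho^{1/2-j}$. The left edge is symmetric.

We claim that $k\ne0$. Otherwise $U_3$ is harmonic in $\Omega$ and tends to zero on the closed plate, so $U_3=0$ by the maximum principle. Then $\|U\|_2^2=\int U_3=0$, and $e_3=\nabla p_0$. This is impossible, since $\Omega$ contains closed vertical loops.

Let $V$ be a time-independent test field which vanishes near the left edge and equals $c_Ve_1$ near the right edge, with $c_V$ constant. Then
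\begin{equation}\label{suction}
\int_\Omega U\otimes U:\nabla V=\pi k^2c_V.
\end{equation}
This is the classical edge suction. Indeed, $U\otimes U-\frac12|U|^2\mathrm{Id}$ is divergence-free. Integrate by parts outside a small cylinder around the right edge. The faces contribute nothing, because $U_3=V_3=0$ there. The cylinder $\xi=\varrho e^{i\theta}$ contributes
\[
-\frac{c_V}2\int_{-\pi}^\pi\operatorname{Re}\big((U_1-iU_3)^2e^{i\theta}\big)\varrho\,d\theta,
\]
which tends to $\pi k^2c_V$ by \eqref{edge}.

\subsection{Proof of Theorem \ref{T1}}
Let $\tilde u=u-U$. Since $\tilde u\in\mathcal H$,
\begin{equation}\label{I}
I=-\int_\Omega\tilde u\cdot U=e+\tfrac12\|\tilde u\|_2^2,\qquad0\le I\le2\|U\|_2^2.
\end{equation}
Fix a smooth function $\eta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We use only rational lengths $\ell\in(0,\frac18]$, so that one null set of times serves for all the test fields below.

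\emph{Upper bound.} Define $U_\ell$ by replacing $\Psi$ with $(1-\eta(\varrho/\ell))\Psi$ near each edge. This is a test field, and
\begin{gather*}
\|U-U_\ell\|_2^2\lesssim\ell,\qquad\|\nabla U_\ell\|_\infty\lesssim\ell^{-3/2},\\
\int_\Sigma|U_\ell|^3\lesssim\ell^{-1/2},\qquad\int_\Sigma|U_\ell|^2\lesssim|\log\ell|.
\end{gather*}
By \eqref{suction}, $\int U\otimes U:\nabla U_\ell=0$. The field $(\nabla U_\ell+\nabla U_\ell^T)U-\nabla|U_\ell|^2$ has size $O(\ell^{-2})$. Because $U$ is irrotational, it is supported within distance $\ell$ of the edges. As $\tilde u$ is orthogonal to $\nabla|U_\ell|^2$, we get
\[
\Big|\int_\Omega u\otimes u:\nabla U_\ell\Big|\lesssim\ell^{-1}\|\tilde u\|_2+\ell^{-3/2}\|\tilde u\|_2^2\lesssim\ell^{-1/2}+\ell^{-3/2}I.
\]
Also $I\le|\int\tilde u\cdot U_\ell|+C\sqrt{\ell I}$ by \eqref{I}. Apply \eqref{law} with $V=U_\ell$. For a.e. $t\le\ell^{3/2}$,
\[
I(t)\lesssim\sqrt{\ell I(t)}+\ell+\ell^{-3/2}\int_0^tI+\begin{cases}\ell^{1/3}I(t)^{2/3},&\Lambda=\infty,\\(\Lambda\ell^{3/2}|\log\ell|\,I(t))^{1/2},&\Lambda<\infty.\end{cases}
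\]
If $\Lambda<\infty$, take $\ell$ so small that $\Lambda\ell^{1/2}|\log\ell|\le1$. The inequalities of Young and Gr\"onwall give $I(t)\lesssim\ell$ for a.e. $t\le\ell^{3/2}$. This is the upper bound in \eqref{drag}.

\emph{Lower bound.} Near the right edge, let $V_\ell=(\p_3,0,-\p_1)\big(x_3\eta(\varrho/\ell)\big)$, and extend it by zero. This test field equals $e_1$ for $\varrho\le\ell/2$ and vanishes for $\varrho\ge\ell$. It satisfies $|V_\ell|\lesssim1$ and $|\nabla V_\ell|\lesssim1/\ell$. Moreover $\|U\|_{L^2(\varrho<\ell)}\lesssim\sqrt\ell$. By \eqref{law}, \eqref{suction} and \eqref{I},
\begin{equation}\label{low}
\pi k^2t\le C\ell\sqrt{I(t)}+\frac C\ell\int_0^t\big(I+\sqrt{\ell I}\big)+C\begin{cases}(t\ell)^{1/3}I(t)^{2/3},&\Lambda=\infty,\\(\Lambda t\ell\,I(t))^{1/2},&\Lambda<\infty.\end{cases}
\end{equation}
Choose $\ell\in[Kt^{2/3},2Kt^{2/3}]$, where $K\ge1$ is a large absolute constant and $t$ is small. By the upper bound, the integral term is at most $CK^{-1/2}t$. Fix $K$ so that this is at most $\frac12\pi k^2t$.

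Write $I(t)=\iota\,t^{2/3}$. If $\Lambda<\infty$, assume also $\Lambda t^{1/3}\le1$. Then \eqref{low} gives $1\lesssim\iota^{1/2}+\iota^{2/3}$. This is the lower bound in \eqref{drag}.

\emph{Large times.} Take $\ell=\frac18$ in \eqref{low}. Since $I$ is bounded by \eqref{I},
\[
\pi k^2t\le C\int_0^t\sqrt I\,ds+o(t)\qquad(t\to\infty).
\]
The Cauchy--Schwarz inequality gives the last statement of \eqref{drag}. \qed

\end{document}
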